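\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{defn*}{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\CI}{\mathcal I}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\Op}{\mathsf{Op}}
\newcommand{\sF}{\mathsf F}
\newcommand{\sM}{\mathsf M}
\newcommand{\sk}{\mathsf k}
\newcommand{\sh}{\mathsf h}
\newcommand{\sX}{\mathsf X}

\begin{document}

\begin{center}
{\LARGE\sffamily Covariant renormalisation of singular stochastic PDEs\\[1mm] on closed manifolds}
\end{center}
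\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.8cm}

\begin{center}
\begin{minipage}{0.85\textwidth}
\small\textbf{\textsf{Abstract.}} The convergence of renormalised solutions of subcritical singular stochastic PDEs is known in general on flat space, and for a few equations on closed Riemannian manifolds. We prove it on every closed manifold, in the whole subcritical regime, for bundle-valued systems driven by white noise or by a fractional integral of white noise. The counterterms are polynomial in the curvatures and their covariant derivatives, with diverging constants that depend neither on the manifold nor on the nonlinearity. For second order equations, all the counterterms that involve the unknown are those of flat space. The result covers the $\Phi^4_{4-\delta}$ equation on four-manifolds and the stochastic Yang--Mills--DeTurck flow on three-manifolds.
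\end{minipage}
\end{center}

\vspace{0.5cm}

\section{Introduction}

This work is about singular parabolic systems
\begin{equation}\label{EqMain}
(\partial_t+L)u=F_0(x,u,\nabla u,\dots)+F_1(x,u,\nabla u,\dots)\,\xi
\end{equation}
on a closed Riemannian manifold $M$. The unknown is a section of a vector bundle with a metric connection. The operator $L=(-\Delta)^{q/2}$ is a power of the connection Laplacian, of even order $q$, and $\xi$ is a white noise or a fractional integral of a white noise. The case $q=2$ contains the generalised KPZ and parabolic Anderson equations and the Langevin dynamics of the $\Phi^4$ and Yang--Mills theories.

On a flat torus, subcritical systems are covered by Hairer's theory of regularity structures \cite{Hai}, together with the works of Bruned, Chandra, Chevyrev, Hairer and Zambotti \cite{BHZ,CH,BCCH}. One replaces $\xi$ by a smooth approximation $\xi^\epsilon$ and adds to the equation one counterterm for each divergent decorated tree. The BPHZ theorem provides constants in front of these counterterms for which the renormalised trees converge, and the solutions then converge too. This theorem was first proved by Chandra and Hairer \cite{CH}. Proofs based on a spectral gap inequality were given by Linares, Otto, Tempelmayr and Tsatsoulis \cite{LOTT}, Hairer and Steele \cite{HSt}, and Bailleul and Hoshino \cite{BH}. All of them use translation invariance.

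Bailleul and Bruned \cite{BB1} derived the renormalised equation from Bruned's preparation maps \cite{Bru}, which renormalise a tree at its root. Their argument is pointwise, and they extended it in \cite{BB2} to counterterms that vary in space. This leaves two questions on a manifold. Are there counterterms for which the solutions converge? Can they be written in terms of the local geometry and of finitely many constants? The second question matters as much as the first. If arbitrary functions are allowed in the counterterms, then the equation has an infinite dimensional family of solutions, and nothing relates the solutions on two different manifolds.

Several equations have been treated one at a time. The parabolic Anderson model on surfaces was solved by Bailleul and Bernicot \cite{BaBe} and by Dahlqvist, Diehl and Driver \cite{DDD}, and the $\Phi^4_3$ model by Bailleul, Dang, Ferdinand and T\^o \cite{BDFT}. Hairer and Singh \cite{HSi} extended the analytic and algebraic parts of regularity structures to manifolds and vector bundles. They obtained the stochastic estimates for three examples, and observed that curvature can be needed in the counterterms. The closest general result is that of Broux, Singh and Steele \cite{BSS}, who prove the BPHZ theorem for operators with variable coefficients on flat space and stationary noises. Their counterterms are functions of a finite jet of the coefficients. They identify a geometric BPHZ theorem as the missing part of the theory on manifolds.

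\smallskip

We answer both questions positively, with no assumption on the nonlinearity other than subcriticality. Our main result, Theorem \ref{ThmMain}, states that the solutions of
\begin{equation}\label{EqRen}
(\partial_t+L)u=F_0(u)+F_1(u)\,\xi^\epsilon+\sum_{\tau}\frac1{S(\tau)}\sum_{k+w\le-|\tau|}c^\epsilon_{\tau,k,w}\,\nabla^{(k)}F_\tau(u)
\end{equation}
converge in probability, up to an explosion time, to a limit that does not depend on the mollifier. The sum is finite. The number $|\tau|$ is the degree of the tree $\tau$, and $\nabla^{(k)}F_\tau(u)$ is its elementary differential with $k$ covariant derivatives. The tensor $c^\epsilon_{\tau,k,w}$ is a linear combination of contractions of the curvatures and their derivatives, of scaling weight $w$. \emph{The coefficients of this combination are the same for all manifolds of a given dimension, all bundles of given ranks, all connections and all nonlinearities.} The terms with $w=0$ are the BPHZ constants of flat space.

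When $q=2$, curvature only enters \eqref{EqRen} through a deterministic source term. The generalised KPZ systems are thus renormalised on every closed manifold by their flat constants. The $\Phi^4_{4-\delta}$ equation on a four-manifold and the Yang--Mills--DeTurck flow on any principal bundle over a three-manifold only need a mass term, which does not depend on the manifold. We do not treat noises rougher than white noise or manifolds with a boundary. For distribution-valued solutions we take, as in \cite{BCCH}, initial conditions that are perturbations of an explicit random field.

\smallskip

The proof runs the recursion of preparation maps with kernels truncated at a length $2^{-n}$, and compares consecutive values of $n$. The difference is a local function of the noise, so its fluctuations average out. Its expectation is the place where translation invariance is normally used. We replace that invariance by a stronger induction hypothesis, which bounds all parameter derivatives of the renormalised trees, for all smooth families of geometries at once. Applied to the translates of a geometry, this hypothesis gives pointwise bounds on expectations. Applied to its blow-ups at a point, it gives their expansion in the curvature.

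Several ingredients come from earlier work. Effective equations at each scale were introduced in this subject by Kupiainen \cite{Kup} and Duch \cite{Duch}; see also \cite{CF,BM}. The use of the wave equation to localise functions of the Laplacian goes back to Cheeger, Gromov and Taylor \cite{CGT}, and Bauerschmidt \cite{Bau} used it to build finite range decompositions. The requirement that counterterms be local and covariant, and the expansion around the flat metric that produces them, are due to Hollands and Wald \cite{HW} in perturbative quantum field theory; see also Kopper and M\"uller \cite{KM}. We use no earlier BPHZ theorem, and we solve the equation directly from the renormalised trees, without modelled distributions.

\smallskip

Section \ref{SecTrees} introduces the kernels, the trees and the class of counterterms. The BPHZ theorem on manifolds is Theorem \ref{ThmBPHZ}, in Section \ref{SecBPHZ}. Section \ref{SecForces} is deterministic, and shows that the solution is a locally Lipschitz function of the renormalised trees. Theorem \ref{ThmMain} and the examples are in Section \ref{SecMain}.

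\medskip

\noindent\textbf{\textsf{Notation --}} \emph{Scale $n$} refers to lengths $2^{-n}$ and times $2^{-qn}$, and balls in $\RR\times M$ are parabolic. For a large integer $r$ and a section $f$ over $\RR\times M$, or over a power of that space, set
\[
\|f\|_n:=\max_{a+p\le r}2^{-n(qa+p)}\|\partial_t^a\nabla^pf\|_\infty .
\]
A \emph{bump at scale $n$} is a section $\phi$ supported in a ball of radius $2^{-n}$ with $\|\phi\|_n\le2^{n(q+d)}$, where $d=\dim M$. We write $\|f\|_n^*$ for the supremum of $|\langle f,\phi\rangle|$ over these bumps. Norms at consecutive scales are equivalent, and a partition of unity gives $\|f\|_n^*\lesssim\|f\|_i^*$ for all $i\ge n$. An estimate involving $\|\cdot\|_\Omega$ holds in $L^s(\Omega)$ for each finite $s$.

\section{Decorated trees and natural counterterms}\label{SecTrees}

\subsection{The equation and its kernels}

Fix a dimension $d$, an even integer $q\ge2$ and two ranks. A \emph{geometry} $\fg$ consists of a closed Riemannian manifold $(M,g)$ of dimension $d$ and of two Euclidean vector bundles $E,E'$ of these ranks, with metric connections. On each bundle, $\Delta=-\nabla^*\nabla$ and $L=(-\Delta)^{q/2}$. The unknown takes values in $E$.

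Let $W$ be an $E'$-valued white noise, either on $\RR\times M$, or on $M$ and constant in time. Set $d_*=d+q$ in the first case and $d_*=d$ in the second. For $0\le\beta<d_*/2$, the noise and its degree are
\[
\xi:=(1+\partial_t+L)^{-\beta/q}\,W,\qquad \alpha:=\beta-d_*/2\in[-d_*/2,0).
\]

\begin{defn*}
The system \eqref{EqMain} is \textbf{\textsf{subcritical}} if there is a non-integer $\gamma<\alpha+q$ such that $F_1$ is a smooth function of $x$ and $(\nabla^pu)_{p<\gamma}$, and $F_0$ is a finite sum of terms
\begin{equation}\label{EqSub}
f\big(x,(\nabla^pu)_{p<\gamma}\big)\big(\nabla^{p_1}u,\dots,\nabla^{p_m}u\big),\qquad p_i>\gamma,\qquad\sum_{i=1}^m(p_i-\gamma)<q-\gamma,
\end{equation}
where $m\ge0$ and $f$ is smooth with values in $m$-linear maps. We call $\sum_i(p_i-\gamma)$ the order of the term.
\end{defn*}

This is the usual power counting condition. Linear terms of order less than $q$ can be put in $F_0$, so for $q=2$ any Laplace type operator is covered.

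For a function $\sk$ on $\RR^2$, set $\sk^\lambda(t,s):=\lambda^{-q-1}\sk(\lambda^{-q}t,\lambda^{-1}s)$ and
\[
\big(\Op(\sk)f\big)(t):=\iint\sk(t',s)\cos\big(s\sqrt{-\Delta}\big)f(t-t')\,dt'ds.
\]
A \emph{mollifier} is a function $\varrho\in C_c^\infty((-1,1)^2)$ with integral one. For $\epsilon\in(0,1]$ we put $W^\epsilon:=\Op(\varrho^\epsilon)W$ and $\xi^\epsilon:=\Op(\varrho^\epsilon)\xi$.

Let $\sh(t,\cdot)$ have Fourier transform $e^{-t\omega^q}$ for $t>0$, and let $\sh=0$ for $t\le0$. This function is smooth away from the origin, and $\Op(\sh)=(\partial_t+L)^{-1}$. Fix $\chi\in C_c^\infty((-1,1)^2)$ equal to one near the origin, and set $\chi_n(t,s):=\chi(2^{qn}t,2^ns)$. For $0\le m\le n$, define
\[
K^{\ge n}:=\Op(\chi_n\sh),\qquad K^{[m,n)}:=K^{\ge m}-K^{\ge n},\qquad K_n:=K^{[n,n+1)}.
\]
The operator $K_{-1}:=\Op(\sh)-K^{\ge0}$ has a smooth kernel. All these operators are causal.

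If $\beta>0$, then $\xi=\Op\big(t^{\beta/q-1}e^{-t}\sh/\Gamma(\beta/q)\big)W$, and we define $J^{\ge n}$ and $J_n$ from this kernel in the same way. If $\beta=0$, we set $J^{\ge n}=\mathrm{Id}$ and $J_n=0$. Dropping $\epsilon$ from the notation, we write
\[
\xi^{\ge n}:=J^{\ge n}W^\epsilon,\qquad\xi^{<n}:=\xi^\epsilon-\xi^{\ge n},\qquad\xi^{[m,n)}:=\xi^{\ge m}-\xi^{\ge n}.
\]
For $n\geq0$, the operators $2^{nq}K_n$ and $2^{n\beta}J_n$ have the form $\Op(\sk^\lambda)$, with $\lambda=2^{-n}$ and $\sk$ in a bounded subset of $C_c^\infty((-1,1)^2)$.

\subsection{Families of geometries}

A \emph{family} $(\fg_\theta)$ is a geometry whose metric and connections depend smoothly on a parameter $\theta$ in a compact manifold with corners. The manifold $M$ and the Euclidean bundles stay fixed. We couple the white noises by asking that $W_\theta\sqrt{\mathrm{vol}_\theta}$ be independent of $\theta$.

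For $j\ge0$, the \emph{shrunk geometry} $\fg^j$ has metric $4^{-j}g$ and the same connections as $\fg$. Kernels, noises and norms on $\fg^j$ always refer to that metric. Up to normalisation, scale $n\ge j$ on $\fg^j$ is scale $n-j$ on $\fg$.

We also need blow-ups. In a chart and in orthonormal frames of the bundles, $\fg$ is given by a matrix $g$ and connection forms $A$. Fix a large $R$ and a cutoff $\chi_R$ equal to one on $B(0,2R)$ and supported in $B(0,3R)$. The \emph{blow-up} $\fg_{x,\lambda}$ is the geometry on the torus $\TT:=(\RR/10R\mathbb Z)^d$ with trivial bundles, and with metric and connection forms
\[
g(x)+\chi_R(y)\big(g(x+\lambda y)-g(x)\big),\qquad\lambda\chi_R(y)A(x+\lambda y).
\]
For $\lambda_0$ small it depends smoothly on $(x,\lambda)$, with $\lambda\in[0,\lambda_0]$, and it is flat for $\lambda=0$. On $B(0,2R)$ it is isomorphic to a neighbourhood of $x$ with lengths multiplied by $1/\lambda$.

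\begin{lem}\label{LemKernel}
Let $(\fg_\theta)$ be a family, let $\sk$ range over a bounded subset of $C_c^\infty((-1,1)^2)$, and let $0<\lambda\le2^{-n}\le2^{-j}\le1$. The following holds on $\fg_\theta^j$, uniformly in these data.
\begin{enumerate}
\item[(a)] The value of $\Op(\sk^\lambda)f$ at a point depends only on $f$ and on the geometry within distance $\lambda$ of that point.
\item[(b)] The kernel of $\Op(\sk^\lambda)$ and its $\theta$-derivatives are $O(\lambda^{-q-d})$. Each space derivative costs $\lambda^{-1}$ and each time derivative costs $\lambda^{-q}$.
\item[(c)] One has $\|\partial_\theta^a\nabla^p\Op(\sk^\lambda)f\|_n\lesssim\lambda^{-p}\|f\|_n$, for all $a,p$ and $r$.
\end{enumerate}
\end{lem}

\begin{proof}
Point (a) is the finite propagation speed of the wave equation. For the rest we can take $j=0$, by scaling. Integration by parts in $s$ gives
\[
\Op(\sk)=\Op\big((1-\partial_s^2)^m\sk\big)(1-\Delta)^{-m}
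\]
for every $m$. By Duhamel's formula, each $\theta$-derivative of the wave propagator loses a bounded number of Sobolev derivatives. So $\Op(\sk)$ has a kernel that is jointly smooth in its arguments and in $\theta$. This settles the case $\lambda\ge\lambda_0$.

For $\lambda\le\lambda_0$, work in finitely many charts. By (a) and scaling,
\[
\big(\Op(\sk^\lambda)f\big)(t,x)=\iint\mathcal K(\theta,x,\lambda,t',y)\,f(t-\lambda^qt',x+\lambda y)\,dt'dy,
\]
where $\mathcal K$ is the kernel of $\Op(\sk)$ between $0$ and $y$ for the blow-up $(\fg_\theta)_{x,\lambda}$. These blow-ups form a family, so all derivatives of $\mathcal K$ are bounded. This gives (b). After an integration by parts in $y$, the operator $\lambda^p\nabla^p\Op(\sk^\lambda)$ has the same form, which gives (c).
\end{proof}

\subsection{Renormalised trees}

Our trees are defined recursively by
\[
\tau=\zeta^l\,\CI_{p_1}(\tau_1)\cdots\CI_{p_m}(\tau_m),\qquad l\in\{0,1\},\quad m\ge0,\quad0\le p_i<q.
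\]
We keep track of the order of the factors and set $S(\tau):=m!\prod_iS(\tau_i)$. The symbol $\CI_p$ is a \emph{kernel edge}, of degree $q-p$. The symbol $\zeta$ is a \emph{noise edge}, of degree $\alpha$, and has no node at its upper end. The degree $|\tau|$ is the sum of the degrees of the edges. We write $\one$ for the tree with no edge, $\#\tau$ for the number of nodes, and $\tau_e$ for the tree above a kernel edge $e$. A subtree may contain a node without containing its noise edge.

For a node $b$, let $l_b$ be its number of noise edges and $E_b$ its set of outgoing kernel edges. There are $\#\tau-1$ kernel edges, so for every real $\gamma'$
\begin{equation}\label{EqDegree}
|\tau|=\gamma'-q+\sum_b\Big(l_b\alpha+q-\gamma'+\sum_{e\in E_b}(\gamma'-p_e)\Big).
\end{equation}
A tree is \emph{admissible} if each node with a noise has $p_e<\alpha+q$ for all $e\in E_b$, and each node without a noise has $\sum_{e\in E_b}(p_e-\alpha-q)_+<-\alpha$. Subtrees of admissible trees are admissible. Taking $\gamma'=\alpha+q$ in \eqref{EqDegree} gives
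\begin{equation}\label{EqLower}
|\tau|>\alpha\ge-d_*/2\qquad\text{for every admissible }\tau\ne\zeta.
\end{equation}

Attach to a node $b$ the bundle of $E$-valued multilinear maps that have one argument in $(T^*M)^{\otimes p_e}\otimes E$ for each $e\in E_b$, and one argument in $E'$ if $l_b=1$. A \emph{coefficient} of $\tau$ is a smooth section $\Phi$ of the exterior tensor product of these bundles, with one space-time variable per node. Coefficients play the role of the polynomial decorations of \cite{BHZ,BB1}.

Fix the root variable $z=(t,x)$ and expand $\Phi$ in the other variables around $z$. We use normal coordinates and radial parallel transport from $x$, and give time the degree $q$. Let $\nabla^{(k)}\Phi(z)$ be the part of degree $k$ of this expansion. Its components are time derivatives and symmetrised covariant derivatives of $\Phi$ on the diagonal. It is a section of a tensor bundle $V_\tau^k$. Conversely, a section $\psi$ of $V^k_\tau$ defines near the diagonal a coefficient $\sX^k\psi$, namely the homogeneous polynomial with Taylor coefficients $\psi(z)$.

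\begin{defn*}
A \textbf{\textsf{natural tensor of weight $w$}} assigns a tensor field to every geometry. Its components in all orthonormal frames are given by one polynomial in the components of the curvatures of $TM,E,E'$ and of their covariant derivatives. This polynomial is homogeneous of weight $w$, where a curvature counts for $2$ and a derivative for $1$.

A system of \textbf{\textsf{natural counterterms}} is given by $c_\one=\mathrm{Id}$, $c_\zeta=0$ and, for the other admissible trees,
\[
c_\tau\Phi=\sum_{k+w\le-|\tau|}c_{\tau,k,w}\nabla^{(k)}\Phi,
\]
where $c_{\tau,k,w}$ is a natural tensor of weight $w$ with values in $\mathrm{Hom}(V_\tau^k,E)$.
\end{defn*}

Natural tensors of a given type and weight form a finite dimensional space, on which we fix a norm. By Weyl's theorem on orthogonal invariants, this space is spanned by contractions. It is trivial for $w=1$. In orthonormal frames, the value of a natural tensor on $\fg^j$ is $2^{jw}$ times its value on $\fg$.

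Let $\Phi=\bigotimes_b\Phi_b$ be a product coefficient of $\tau$, and let $\sigma$ be a subtree that contains the root. Given operators $K$ and $(\Pi_{\tau_e})$ and a section $\xi'$, define a coefficient $\Phi_\sigma[K\Pi,\xi']$ of $\sigma$ by filling, at the nodes of $\sigma$, the arguments of the edges that are not in $\sigma$. A noise edge receives $\xi'$, and a kernel edge $e$ receives $\nabla^{p_e}K\Pi_{\tau_e}\big(\bigotimes_{b\in\tau_e}\Phi_b\big)$. The \emph{renormalised trees at scale $n$} are the operators from coefficients to smooth sections of $E$ defined recursively by
\begin{equation}\label{EqPi}
\Pi^n_\tau\Phi:=\sum_{\sigma}c_\sigma\Big(\Phi_\sigma\big[K^{\ge n}\Pi^n,\xi^{\ge n}\big]\Big).
\end{equation}
The sum runs over the subtrees that contain the root. This is the recursion associated with a preparation map in \cite{Bru,BB1}, written covariantly and with truncated kernels. It extends to all coefficients by linearity and continuity. No derivative falls on the root variable of $\Phi$, so $\Pi^n_\tau$ commutes with multiplication by functions of that variable.

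\begin{prop}\label{PropFlow}
For $0\le m\le n$ one has
\begin{equation}\label{EqFlow}
\Pi^m_\tau\Phi=\sum_\sigma\Pi^n_\sigma\Big(\Phi_\sigma\big[K^{[m,n)}\Pi^m,\xi^{[m,n)}\big]\Big).
\end{equation}
\end{prop}

\begin{proof}
Unfolding \eqref{EqPi} writes $\Pi^m_\tau$ as a sum over all sets $C$ of edges. The edges of $C$ carry $\nabla^pK^{\ge m}$ or $\xi^{\ge m}$, and each component of $\tau\setminus C$ carries its counterterm. Split $K^{\ge m}=K^{\ge n}+K^{[m,n)}$ and $\xi^{\ge m}=\xi^{\ge n}+\xi^{[m,n)}$ on each edge of $C$. Let $\sigma$ be the component of the root once the edges that carry a second summand are removed. For fixed $\sigma$, the choices inside $\sigma$ add up to $\Pi^n_\sigma$, and the choices above a kernel edge $e$ that leaves $\sigma$ add up to $\Pi^m_{\tau_e}$.
\end{proof}

\section{A BPHZ theorem on manifolds}\label{SecBPHZ}

\begin{thm}\label{ThmBPHZ}
For every mollifier there are natural counterterms $c^\epsilon$, which vanish on trees with an odd number of noises, with the following properties. For every admissible tree $\tau$ and every $\kappa>0$,
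\begin{equation}\label{EqBoundc}
|c^\epsilon_{\tau,k,w}|\lesssim\epsilon^{|\tau|+k+w-\kappa}.
\end{equation}
If $r$ is large enough, depending on $\tau$, then on every geometry and every compact time interval the sequences $(\Pi^n_\tau)_{n\ge0}$ and $(\xi^{<n})_{n\ge0}$ converge as $\epsilon\to0$, in every $L^s(\Omega)$, for the norms
\begin{equation}\label{EqNorm}
\sup_n\,2^{n(|\tau|-\kappa)}\sup_{\|\Phi\|_n\le1}\|\Pi^n_\tau\Phi\|_n^*\qquad\text{and}\qquad\sup_n\,2^{n(\alpha-\kappa)}\|\xi^{<n}\|_n .
\end{equation}
The limits do not depend on the mollifier.
\end{thm}

The rest of this section proves the theorem. Define $n_\epsilon$ by $2^{-n_\epsilon-1}<\epsilon\le2^{-n_\epsilon}$. We construct $c_\tau$ by induction on the number of edges, and prove \eqref{EqBoundc} along with two statements.
\begin{enumerate}
\item[(A)] There is an integer $r$ such that, for every family, every $a$ and every $\kappa>0$, one has on $\fg_\theta^j$
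\[
\big\|\partial_\theta^a\langle\Pi^n_\tau\Phi,\phi\rangle\big\|_\Omega\lesssim2^{-n(|\tau|-\kappa)}\|\Phi\|_n,
\]
uniformly in $\epsilon$, $\theta$, $0\le j\le n_\epsilon$, $n\ge j$, and bumps $\phi$ at scale $n$.
\item[(B)] For every geometry and fixed $n,\Phi,\phi$, the variable $\langle\Pi^n_\tau\Phi,\phi\rangle$ converges in every $L^s(\Omega)$ to a limit that does not depend on the mollifier.
\end{enumerate}
It is important that $r$ depends neither on the family nor on $a$. By the Leibniz rule, $\Phi$ and $\phi$ may depend smoothly on $\theta$ in (A) and in the estimates below.

Both statements are clear for $\tau=\one$. By Lemma \ref{LemKernel}(b) and Schur's test, the $\theta$-derivatives of $\Op(\varrho^\epsilon)$ and of $2^{n\beta}J^{\ge n}$ are bounded on $L^2$. Testing $W$ against a bump gives a Gaussian variable of size $2^{nd_*/2}$. So (A) and (B) hold for $\tau=\zeta$, and also for $W^\epsilon$, with degree $-d_*/2$.

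From now on $\tau$ has a kernel edge, and everything is known for trees with fewer edges. Set
\[
\delta^i:=\Pi^i_\tau-\Pi^{i+1}_\tau\quad(i<n_\epsilon),\qquad\delta^{n_\epsilon}:=\Pi_\tau^{n_\epsilon}-c_\tau .
\]
These operators do not involve $c_\tau$, which remains to be chosen. For $n\le n_\epsilon$,
\begin{equation}\label{EqTelescope}
\Pi^n_\tau=c_\tau+\sum_{i=n}^{n_\epsilon}\delta^i .
\end{equation}
By Lemma \ref{LemKernel}(a), there is $R$, depending only on $\tau$, such that $(\delta^i\Phi)(z)$ involves $\Phi$, $W$ and the geometry only within distance $R2^{-i}$ of $z$. We use this $R$ in the blow-ups.

\subsection{Increments and fluctuations}\

\smallskip

\noindent\textit{Step 1. Scales below $\epsilon$.} Let $n\ge n_\epsilon$. For a product coefficient, each term of the unfolded formula \eqref{EqPi} is built from three operations. We estimate them in $\|\cdot\|_n$ on a ball of radius $O(2^{-n})$, together with their $\theta$-derivatives.
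\begin{itemize}
\item Multiplication by $\xi^{\ge n}$ costs $2^{-n\beta}\epsilon^{-d_*/2}\lesssim2^{-n\alpha}$ in every moment, by Lemma \ref{LemKernel} and the Sobolev embedding.
\item The operator $\nabla^pK^{\ge n}$ costs $2^{-n(q-p)}$, by Lemma \ref{LemKernel}(c).
\item The operator $c_{\sigma,k,w}\nabla^{(k)}$ uses $k$ derivatives and costs $\epsilon^{|\sigma|+k+w-\kappa}2^{jw}2^{nk}\lesssim2^{-n(|\sigma|-\kappa)}$, since the exponent of $\epsilon$ is negative.
\end{itemize}
A general coefficient is reduced to products by a cutoff at scale $n$ and a Fourier expansion in local frames, at the price of a fixed increase of $r$. Hence $\Pi^n_\tau-c_\tau$ satisfies (A) for $n\ge n_\epsilon$. So will $\Pi^n_\tau$, once \eqref{EqBoundc} is proved for $\tau$.

\smallskip

\noindent\textit{Step 2. One increment.} We claim that for $j\le i\le n_\epsilon$ and bumps $\phi$ at scale $i$,
\begin{equation}\label{EqIncrement}
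\big\|\partial_\theta^a\langle\delta^i\Phi,\phi\rangle\big\|_\Omega\lesssim2^{-i(|\tau|-\kappa)}\|\Phi\|_i ,
\end{equation}
where the norm of $\Phi$ is only taken within distance $2R2^{-i}$ of the diagonal. For $i=n_\epsilon$ this is Step 1.

For $i<n_\epsilon$, identity \eqref{EqFlow} writes $\delta^i$ as a sum over $\sigma\ne\tau$. The term of $\sigma$ involves the tensor product of $\Pi^{i+1}_\sigma$, of the $\Pi^i_{\tau_e}$, and of one copy of $W^\epsilon$ for each noise edge that leaves $\sigma$. This tensor product is paired with the product of $\phi$, $\Phi$ and the kernels of $\nabla^{p_e}K_i$ and $J_i$. The latter product is smooth at scale $i$, by Lemma \ref{LemKernel}(b), so we can cut it off and expand it in a Fourier series. We obtain a series of products of variables of the form considered in (A), for smaller trees and for $W^\epsilon$. After a fixed increase of $r$, the absolute values of the scalar factors in this series add up to at most a constant times
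\[
\|\Phi\|_i\prod_{\text{kernel edges leaving }\sigma}2^{-i(q-p_e)}\prod_{\text{noise edges leaving }\sigma}2^{-i\beta},
\]
and the same holds for their $\theta$-derivatives. H\"older's inequality gives \eqref{EqIncrement}. The test functions in the series do not depend on $\epsilon$, so (B) holds for $\delta^i$, for each fixed $i$.

\smallskip

\noindent\textit{Step 3. Fluctuations.} Let now $\phi$ be a bump at a scale $n$ with $j\le n\le i$. Cut it by a partition of unity at scale $i$ in the variables on which $W$ depends. There are $O(2^{(i-n)d_*})$ pieces. Each is a combination of bumps at scale $i$ with total weight $O(2^{(n-i)d_*})$. Hence \eqref{EqIncrement} also holds for $\phi$. By locality, the contributions of the pieces split into a bounded number of groups of independent variables. The Marcinkiewicz--Zygmund inequality then gives
\begin{equation}\label{EqFluct}
\big\|\partial_\theta^a\langle\delta^i\Phi-\EE\delta^i\Phi,\phi\rangle\big\|_\Omega\lesssim2^{(n-i)d_*/2}\,2^{-i(|\tau|-\kappa)}\|\Phi\|_n .
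\end{equation}
By \eqref{EqLower}, this is geometrically summable over $i\ge n$ for $\kappa$ small. So $\Pi^n_\tau-\EE\Pi^n_\tau$ satisfies (A) and (B), whatever $c_\tau$ is.

\subsection{Expectations and curvature}

The law of $W$ is invariant under time translations, and $\delta^i$ commutes with functions of the root variable. Hence
\[
\EE\big[\delta^i(\sX^k\psi)\big](t,x)=\mu^i_k(\fg,x)\,\psi(t,x)
\]
for a tensor $\mu_k^i(\fg,x)$, as soon as $2R2^{-i}$ is less than the injectivity radius. This tensor is determined by the isomorphism class of $\fg$ on the ball of radius $R2^{-i}$ around $x$.

\smallskip

\noindent\textit{Step 4. Pointwise bounds.} Let $(\fh_\theta)$ be a family on $\TT$, with trivial bundles and with metrics close to the Euclidean one. We claim that
\begin{equation}\label{EqPointwise}
\big|\partial_\theta^a\mu_k^i(\fh_\theta^i,y)\big|\lesssim2^{-i(|\tau|+k-\kappa)},\qquad0\le i\le n_\epsilon,\quad y\in\TT.
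\end{equation}
Here tensors are written in constant frames that are orthonormal for the shrunk Euclidean metric.

Let $f(y)$ be a component of $\partial_\theta^a\mu_k^i(\fh_\theta^i,y)$. The translates $\fh_\theta(y+\cdot)$ form a family with parameter $(\theta,y)$. Apply \eqref{EqIncrement} to this family, with $j=i$ and $\Phi=\sX^k\psi$ for a constant $\psi$. This coefficient and its parameter derivatives have norm $O(2^{-ik})$. The whole shrunk torus has size $O(2^{-i})$, so for every multi-index $a'$ and every function $\varphi$ on $\TT$ we obtain
\[
\Big|\partial_y^{a'}\int_\TT f(y+y')\varphi(y')\,dy'\Big|\lesssim2^{-i(|\tau|+k-\kappa)}\|\varphi\|_{C^r}.
\]
Since $r$ does not depend on $a'$, we can take for $\varphi$ a Fourier mode and use up to $r+d+1$ derivatives. This gives
\[
|\hat f(\ell)|\lesssim2^{-i(|\tau|+k-\kappa)}(1+|\ell|)^{-d-1},
\]
and \eqref{EqPointwise} follows.

For fixed $i$, each Fourier coefficient of $\mu^i_k(\fh^i_\theta,\cdot)$ converges as $\epsilon\to0$, by Step 2. So $\mu^i_k(\fh^i_\theta,0)$ converges. By \eqref{EqPointwise}, it does so with all its $\theta$-derivatives.

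\smallskip

\noindent\textit{Step 5. Choice of the counterterm.} Fix $k\le-|\tau|$ and put $w_k:=\lfloor-|\tau|-k\rfloor$. Given a geometry and orthonormal frames at a point $x$, take the blow-up $\fg_{x,\lambda}$ in the associated normal coordinates and radially parallel frames. Its metric and connection forms have an expansion
\[
\fg_{x,\lambda}=\fg_{\mathrm{flat}}+\chi_R\sum_{2\le w\le w_k}\lambda^w\mathfrak p_w+\lambda^{w_k+1}\mathfrak r_\lambda ,
\]
with $\mathfrak r_\lambda$ smooth. Each $\mathfrak p_w$ is a polynomial in $y$ of degree at most $w$, whose coefficients are natural tensors of weight $w$ evaluated at $x$; see \cite{ABP}.

Consider $\mu^i_k(\fh^i,0)$ as a function of the geometry $\fh$. By Step 4 it is smooth on the family $\fg_{\mathrm{flat}}+\chi_R\sum_w\mathfrak p'_w+s\,\mathfrak r_\lambda$, whose parameters are $\lambda$, a small number $s$ and small polynomials $\mathfrak p'_w$. By the chain rule, the Taylor coefficient of order $w\le w_k$ at $\lambda=0$ of
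\begin{equation}\label{EqLambda}
\lambda\longmapsto\mu^i_k\big((\fg_{x,\lambda})^i,0\big)
\end{equation}
does not involve $\mathfrak r$, and is a polynomial of weight $w$ in $\mathfrak p_2,\dots,\mathfrak p_w$. The coefficients of this polynomial are derivatives with respect to the $\mathfrak p'$ at the flat geometry, so they do not depend on $\fg$. By locality, \eqref{EqLambda} transforms as a tensor under a change of frames at $x$. The Taylor coefficient is therefore a natural tensor of weight $w$, which we denote by $2^{iw}\mu^i_{k,w}$. By Step 4, $\mu^i_{k,w}$ converges as $\epsilon\to0$ and
\begin{equation}\label{EqBoundMu}
|\mu^i_{k,w}|\lesssim2^{-i(|\tau|+k+w-\kappa)}.
\end{equation}
We define
\begin{equation}\label{EqDefc}
c_{\tau,k,w}:=-\sum_{i=0}^{n_\epsilon}\mu^i_{k,w}.
\end{equation}
Then \eqref{EqBoundc} holds, and Step 1 gives (A) for $n\ge n_\epsilon$. If $\tau$ has an odd number of noises, then $\delta^i$ is odd in $W$, so $c_\tau=0$.

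\smallskip

\noindent\textit{Step 6. Bound on the expectation.} Let $(\fg_\theta)$ be any family. Its blow-ups form a new family, with parameters $\theta$, the frames, and $\lambda\in[0,2^{-i_0}]$, for some $i_0$ that depends on $(\fg_\theta)$. Take $i\ge j+i_0$ and $\lambda=2^{j-i}$. The ball of radius $2R2^{-i}$ around $x$ in $\fg^j_\theta$ is then isomorphic to the ball of the same radius around $0$ in $((\fg_\theta)_{x,\lambda})^i$. So $\mu^i_k(\fg^j_\theta,x)$ is the value of \eqref{EqLambda} at $\lambda$. Taylor's formula and \eqref{EqPointwise} give
\begin{equation}\label{EqExpansion}
\Big|\partial_\theta^a\Big(\mu^i_k-\sum_{w\le w_k}\mu^i_{k,w}\Big)(\fg^j_\theta,x)\Big|\lesssim2^{(j-i)(w_k+1)}\,2^{-i(|\tau|+k-\kappa)}.
\end{equation}

Let $j+i_0\le n\le n_\epsilon$. Near the diagonal, write $\Phi=\sum_{k\le-|\tau|}\sX^k\nabla^{(k)}\Phi+\Phi'$. By \eqref{EqTelescope} and \eqref{EqDefc},
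\begin{equation}\label{EqMean}
\begin{split}
\EE\,\Pi^n_\tau\Phi=\sum_{i=n}^{n_\epsilon}\EE\,\delta^i\Phi'
&+\sum_{k\le-|\tau|}\sum_{i=n}^{n_\epsilon}\Big(\mu^i_k-\sum_{w\le w_k}\mu^i_{k,w}\Big)\nabla^{(k)}\Phi\\
&-\sum_{k\le-|\tau|}\sum_{w\le w_k}\sum_{i=0}^{n-1}\mu^i_{k,w}\nabla^{(k)}\Phi.
\end{split}
\end{equation}
Assume $\|\Phi\|_n\le1$, so that $|\nabla^{(k)}\Phi|\lesssim2^{nk}$, and test against a bump at scale $n$.
\begin{itemize}
\item Let $k_0$ be the least nonnegative integer greater than $-|\tau|$. After a fixed increase of $r$, Taylor's formula gives $\|\Phi'\|_i\lesssim2^{(n-i)k_0}$ within distance $2R2^{-i}$ of the diagonal. The terms of the first sum are thus $O(2^{(n-i)k_0}2^{-i(|\tau|-\kappa)})$.
\item By \eqref{EqExpansion}, and since $j\le n$, the terms of the second sum are $O(2^{(n-i)(k+w_k+1)}2^{-i(|\tau|-\kappa)})$, where $k+w_k+1>-|\tau|$.
\item A natural tensor of weight $w$ gains a factor $2^{jw}\le2^{nw}$ on $\fg_\theta^j$. By \eqref{EqBoundMu}, the terms of the third sum are $O(2^{(n-i)(k+w)}2^{-i(|\tau|-\kappa)})$, where $k+w\le-|\tau|$.
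\end{itemize}
For $\kappa$ small, the three sums are geometric and of size $O(2^{-n(|\tau|-\kappa)})$. The same bounds hold for $\theta$-derivatives. They need no further derivative of $\Phi$, since they only act on the smooth coefficients of $\nabla^{(k)}$ and $\sX^k$.

Together with Step 3, this proves (A) for $n\ge\min(j+i_0,n_\epsilon)$. The remaining values of $n$ are reached by adding at most $i_0$ increments. Each term of \eqref{EqMean} converges for fixed $i$, to a limit that does not depend on the mollifier, so (B) follows by dominated convergence. The induction is complete.

\smallskip

\noindent\textit{Step 7. Suprema.} Fix a geometry and a compact time interval, and cover the corresponding region by $O(2^{n(q+d)})$ balls of radius $2^{-n}$. Increase $r$ once more and expand $\phi\,\Phi$ in a Fourier series. This bounds the supremum over $\Phi$, and over the bumps that meet one ball, by a summable combination of variables of the form considered in (A). In a high enough moment, the maximum over the balls costs a factor $2^{n\kappa}$. As $\kappa$ is arbitrary, the first norm in \eqref{EqNorm} is bounded by a series that converges in $L^s(\Omega)$, uniformly in $\epsilon$. Apply this bound to the difference of two approximations. Each term of the series tends to zero by (B), which gives the convergence.

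The same argument applies to $W^\epsilon$. Since $\alpha<0$ and $\|J_iW^\epsilon\|_n\lesssim2^{-i\beta}\|W^\epsilon\|_i^*$ for $0\le i<n$, it gives the statement on $\xi^{[0,n)}$. Finally, $\xi^{<0}$ is the image of $W^\epsilon$ under a smooth kernel with exponential decay in time, so it converges with all its derivatives. This proves Theorem \ref{ThmBPHZ}. \qed

\begin{rem}
On flat space, \eqref{EqDefc} says that $\EE\,\Pi^0_\tau\sX^k=0$ whenever $\tau\ne\one$ and $|\tau|+k\le0$. So the $c^\epsilon_{\tau,k,0}$ are the BPHZ constants for $K^{\ge0}$ and $\xi^{\ge0}$.

The proof of convergence is unchanged if one adds to \eqref{EqDefc} natural tensors that converge as $\epsilon\to0$. Since $c_\tau$ enters $\Pi^n_\tau$ additively, an induction on $\tau$ shows that this gives all natural counterterms for which the trees converge on every geometry. The freedom for a given equation is thus finite dimensional, and one choice fixes it on all manifolds.
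\end{rem}

\section{Effective forces and stability}\label{SecForces}

\subsection{Definition and properties}

Fix a geometry and a subcritical system with exponent $\gamma$. Write $D_p$ for the fibre derivative in the variable $\nabla^pu$. The \emph{elementary differential} of $\tau$ is the product coefficient
\[
F_\tau(v):=\bigotimes_b\Big(\prod_{e\in E_b}D_{p_e}\Big)F_{l_b}(x,v,\nabla v,\dots).
\]
This completes the definition of \eqref{EqRen}, where $\tau$ ranges over the admissible trees with a kernel edge. We write $\sF^\infty(u)$ for the right hand side of that equation.

Define $F^n_\tau(v)$ in the same way, with $F_0+F_1\xi^{<n}$ in place of $F_0$. The inequality $\sum_e(p_e-\gamma)_+<q-\gamma$ persists when $\gamma$ is increased to $\alpha+q$. So $F_\tau$ and $F_\tau^n$ vanish unless $\tau$ is admissible.

Choose $\nu\in(0,1)$ with $\gamma/\nu\notin\mathbb Z$, such that $3\nu\le\alpha+q-\gamma$ and all terms of $F_0$ have order at most $q-\gamma-3\nu$. Choose an integer $N$ with $\gamma-q+\nu N\ge1$. The \emph{effective force at scale $n$} is
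\[
\sF^n(v):=\sum_{\#\tau\le N}\sF^n_\tau(v),\qquad\sF^n_\tau(v):=\frac1{S(\tau)}\,\Pi^n_\tau F^n_\tau(v).
\]
Let $\sM$ stand for the collection of the $\xi^{<n}$ and of the $\Pi^n_\tau$ with $\#\tau\le N$, for some $\epsilon>0$ and some realisation of $W$. Fix $r$ as in Theorem \ref{ThmBPHZ}, and let $\|\sM\|$ be the sum of the norms \eqref{EqNorm}, with $\kappa=\nu$, over a large enough compact time interval. Set
\[
[v]_{n,a}:=\max_{p<q}2^{-n(p-a)_+}\|\nabla^pv\|_n .
\]
Lemma \ref{LemKernel}(b) gives
\begin{equation}\label{EqSchauder}
\|\nabla^pK_if\|_n\lesssim2^{-i(q-p)}\|f\|_i^*\qquad(0\le i\le n).
\end{equation}

We call an estimate \emph{stable} if it has two properties. First, it is uniform in $n$ and $\epsilon$ when $\|\sM\|$ and the indicated norms of the arguments are bounded. Second, the difference of the estimated quantities for two sets of data obeys the same bound, multiplied by the distance between the data in these norms.

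\begin{prop}\label{PropForce}
\begin{enumerate}
\item[(a)] For $[v]_{n,\gamma}$ bounded and $m\geq0$, one has the stable estimate
\begin{equation}\label{EqPower}
\big\|D^m\sF^n_\tau(v)(h_1,\dots,h_m)\big\|_n^*\lesssim2^{-n(\gamma-q+\nu\#\tau)}\prod_{i=1}^m2^{n\gamma}[h_i]_{n,0}.
\end{equation}
\item[(b)] For $[v]_{n,\gamma}$ bounded, $\mathcal E^n(v):=\sF^{n+1}\big(v+K_n\sF^n(v)\big)-\sF^n(v)$ satisfies the stable estimate $\|\mathcal E^n(v)\|_n^*\lesssim2^{-n(1+\nu)}$.
\item[(c)] The counterterm in \eqref{EqRen} is a finite sum of terms of the form \eqref{EqSub}.
\item[(d)] For fixed $\sM$ and for $v$ in a bounded subset of $C^\infty$, one has $\|\sF^n(v)-\sF^\infty(v)\|_\infty=O(2^{-n})$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Choose one nonzero term of the coefficient at each node $b$. If it comes from $F_0$, let $o_b$ be its order after the derivatives $D_{p_e}$ have been taken. Let $o_b=0$ if it comes from $F_1$, and $o_b=-\alpha$ if it comes from $F_1\xi^{<n}$. Its norm $\|\cdot\|_n$ is then $O(2^{n(o_b+\nu)})$.

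Use \eqref{EqDegree} with $\gamma'=\gamma$. An edge with $p_e>\gamma$ lowers the summand of $b$ and $o_b$ by the same amount, while an edge with $p_e<\gamma$ raises the summand. So each summand exceeds $o_b$ by at least $3\nu$, and
\begin{equation}\label{EqExcess}
|\tau|-\sum_bo_b\ge\gamma-q+3\nu\#\tau .
\end{equation}
The losses in \eqref{EqNorm} add up to at most $2\nu\#\tau$, which proves the case $m=0$. A direction $h$ counts as one more edge, because $\|\nabla^ph\|_n\le2^{-n(\gamma-p)}\,2^{n\gamma}[h]_{n,0}$. The expression is polynomial in $\sM$ and in $(\nabla^pv)_{p>\gamma}$, and smooth in the bounded quantities $(\nabla^pv)_{p<\gamma}$. So the estimate is stable.

(b) Put $\sF^n_\hbar:=\sum_{\#\tau\le N}\hbar^{\#\tau}\sF^n_\tau$, for $\hbar\in[0,1]$. We claim that for $m\le n$,
\begin{equation}\label{EqComposition}
\sF^m_\hbar(v)=\sF^n_\hbar\big(v+K^{[m,n)}\sF^m_\hbar(v)\big)+O(\hbar^{N+1}).
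\end{equation}
Insert \eqref{EqFlow} in the left hand side, and sum first over $\tau$ for a given $\sigma$. A node of $\sigma$ without noise receives the two contributions $F_0+F_1\xi^{<m}$ and $F_1\xi^{[m,n)}$, whose sum is $F_0+F_1\xi^{<n}$. At a node with $k$ kernel edges in $\sigma$, there are $\binom{k+k'}{k}$ ways of inserting $k'$ further ordered branches. This turns the weight $1/(k+k')!$ into $1/(k!\,k'!)$. We obtain the Taylor expansion of the right hand side of \eqref{EqComposition}, which proves the claim.

Apply \eqref{EqComposition} to the scales $n$ and $n+1$. Taylor's formula gives
\[
\mathcal E^n(v)=\int_0^1\frac{(1-\hbar)^N}{N!}\,\partial_\hbar^{N+1}\Big(\sF^{n+1}_\hbar\big(v+K_n\sF^n_\hbar(v)\big)\Big)\,d\hbar .
\]
The integrand is a finite combination of terms $D^m\sF^{n+1}_\tau(\cdot)(h_1,\dots,h_m)$ with $h_i=K_n\sF^n_{\tau_i}(v)$ and $\#\tau+\sum_i\#\tau_i\ge N+1$. By \eqref{EqSchauder} and (a), $2^{n\gamma}[h_i]_{n,0}\lesssim2^{-n\nu\#\tau_i}$. A second use of (a) gives the bound $2^{-n(\gamma-q+\nu(N+1))}\le2^{-n(1+\nu)}$.

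(c) By \eqref{EqExcess}, a tree with $F_\tau\ne0$ and $|\tau|\le0$ has at most $N$ nodes. The operator $\nabla^{(k)}$ raises the order by at most $k\le-|\tau|$, if a time derivative is counted as $q$ space derivatives. By \eqref{EqExcess}, the resulting terms have order less than $q-\gamma$. In particular they contain no time derivative of $u$.

(d) Unfold \eqref{EqPi}. By Lemma \ref{LemKernel}(c), the sections $\xi^{\ge n}$ and $\xi^{<n}$ are bounded in $C^\infty$, and each $\nabla^pK^{\ge n}$ has norm $O(2^{-n})$ on every $C^k$. So the terms that contain such a kernel are $O(2^{-n})$. The trees $\one$ and $\zeta$ contribute $F_0+F_1\xi^\epsilon$. In the remaining terms, a single counterterm $c_\sigma$ with $|\sigma|\le0$ covers all the kernel edges of $\tau$. By \eqref{EqLower}, adding a noise edge to $\sigma$ does not give an admissible tree. Hence $\sigma=\tau$ and $F^n_\tau=F_\tau$, and these terms add up to the counterterm in \eqref{EqRen}.
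\end{proof}

If $\gamma>0$, set $\eta:=\gamma$ and $\bar f:=0$. If $\gamma<0$, the solution may be a distribution, and we remove its rough part as in \cite{BCCH}: set $\eta:=\nu/2$ and $\bar f:=\sF^0(0)$. In both cases, define
\begin{equation}\label{EqPsi}
\Psi:=(\partial_t+L)^{-1}(\vartheta\bar f),\qquad\bar v^n:=K^{[0,n)}\bar f,
\end{equation}
where $\vartheta(t)$ is smooth, zero for $t\le-2$ and one for $t\ge-1$.

\begin{lem}\label{LemShift}
For $[U]_{n,\eta}$ bounded, one has the stable estimates
\[
[\bar v^n+U]_{n,\gamma}\lesssim1,\qquad\big\|\sF^n(\bar v^n+U)-\bar f\big\|_n^*\lesssim2^{-n(\eta-q+\nu/2)}.
\]
\end{lem}

\begin{proof}
For $\gamma>0$ this follows from \eqref{EqPower}. Let $\gamma<0$, so that the forces are polynomials. Write $\sF^0_\hbar(0)=\sum_{k=1}^N\hbar^k\bar f_k$, and let $f^n_k$ be the coefficient of $\hbar^k$ in $\sF^n_\hbar\big(K^{[0,n)}\sF^0_\hbar(0)\big)$. By \eqref{EqComposition}, $f^n_k=\bar f_k$ for $k\le N$. We show by induction on $k$ that
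\[
\|f_k^n\|_n^*\lesssim2^{-n(\gamma-q+\min(k\nu,\,\nu-\gamma))},\qquad2^{n\gamma}\big[K^{[0,n)}\bar f_k\big]_{n,0}\lesssim2^{-n\min(k\nu,\,-\gamma)},
\]
the second bound being for $k\le N$. It follows from the first by \eqref{EqSchauder}, since $k\nu\ne-\gamma$. For the first bound, $f^n_k$ is a combination of terms $D^m\sF^n_\tau(0)\big(K^{[0,n)}\bar f_{k_1},\dots,K^{[0,n)}\bar f_{k_m}\big)$ with $\#\tau+\sum_ik_i=k$. We conclude by \eqref{EqPower}, because
\[
\nu\#\tau+\sum_i\min(k_i\nu,-\gamma)\ge\min(k\nu,\nu-\gamma).
\]
It follows that $[\bar v^n]_{n,\gamma}\lesssim1$, and that $\sF^n(\bar v^n)-\bar f=\sum_{k>N}f^n_k$ has norm $O(2^{n(q-\nu)})$. By \eqref{EqPower} with $m=1$, adding $U$ changes the force by $O(2^{n(q-\nu)})$ as well. Finally, $q-\nu=-(\eta-q+\nu/2)$.
\end{proof}

\subsection{Stability of the solution}

\begin{prop}\label{PropStability}
For every $\Lambda$ there are $T_\Lambda\in(0,1]$ and $C_\Lambda$, independent of $\epsilon$, with the following property. Let $t_0\in[0,\Lambda]$, let $\|\sM\|\le\Lambda$, and let $U_0$ be smooth with $\|U_0\|_{C^\eta}\le\Lambda$. Then the smooth solution of \eqref{EqRen} with $u(t_0)=\Psi(t_0)+U_0$ exists on $[t_0,t_0+T_\Lambda]$. For two such sets of data, $U:=u-\Psi$ satisfies
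\[
\sup_{t\in[t_0,t_0+T_\Lambda]}\|U(t)-U'(t)\|_{C^\eta}\le C_\Lambda\big(\|\sM-\sM'\|+\|U_0-U_0'\|_{C^\eta}\big).
\]
\end{prop}

\begin{proof}
We take $t_0=0$ to lighten the notation. By Proposition \ref{PropForce}(c), the terms of $\sF^\infty$ have smooth coefficients and satisfy $\sum_i(p_i-\eta)_+<q-\eta$. Indeed, for $\gamma<0$ condition \eqref{EqSub} forces $\sum_ip_i\le q-1$. The usual contraction argument in the norm $\max_{p<q}\sup_tt^{(p-\eta)_+/q}\|\nabla^pu(t)\|_\infty$ therefore applies for fixed $\epsilon$. It shows that the smooth solution persists as long as its $C^\eta$ norm stays bounded. It thus suffices to estimate a smooth solution on an interval $[0,T]$, with $T\le1$.

\smallskip

$\bullet$ \textit{Two norms.} Put $f:=\sF^\infty(u)$, $G:=1_{[0,T]}(f-\bar f)$ and
\[
\mathcal X:=\sup_n2^{n(\eta-q)}\|G\|_n^*.
\]
As $f-\bar f$ is bounded, $\mathcal X$ is continuous in $T$ and vanishes at $T=0$. One has $U=e^{-tL}U_0+\sum_{i\ge-1}K_iG$, so \eqref{EqSchauder} gives $\sup_t\|U(t)\|_{C^\eta}\lesssim\|U_0\|_{C^\eta}+\mathcal X$.

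Let $\|\cdot\|^*_{n,t}$ be the supremum over the bumps at scale $n$ supported in $[t,T]\times M$, and set $t_n:=8(N+1)2^{-qn}$. We claim that
\begin{equation}\label{EqWhitney}
\mathcal X\lesssim\sup_n2^{n(\eta-q)}\|f-\bar f\|^*_{n,t_n}.
\end{equation}
Cut a bump at scale $n$ dyadically according to the distance to the times $0$ and $T$. One piece is a bounded multiple of a bump at scale $n$ supported in $[t_n,T]\times M$. For each $i>n$ there is a piece that is a combination of bumps at scale $i$ supported in $[t_i,T]\times M$, with total weight $O(2^{q(n-i)})$. The sum over $i$ converges because $\eta>0$, which proves \eqref{EqWhitney}.

Assume from now on that $\mathcal X\le1$. Define
\[
U^n:=e^{-tL}U_0+K_{-1}(\vartheta\bar f+G)+K^{[0,n)}G,\qquad v^n:=\bar v^n+U^n,\qquad Q^n:=f-\sF^n(v^n).
\]
On $[2^{-qn},T]$ one has $v^n=u-K^{\ge n}f$. On that interval one also has $[U^n]_{n,\eta}\lesssim1$, by \eqref{EqSchauder} and the smoothing properties of $e^{-tL}$.

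The value of $\sF^n(v)$ at time $t$ depends only on $v$ near $[t-N2^{-qn},t]$. Sections can be extended beyond a time interval by reflection, with comparable norms. So Proposition \ref{PropForce} and Lemma \ref{LemShift} can be used on time intervals. In particular,
\begin{equation}\label{EqCrude}
\|Q^n\|^*_{n,t_n/2}\lesssim2^{-n(\eta-q)}.
\end{equation}
By Proposition \ref{PropForce}(d), $Q^n=O(2^{-n})$ uniformly on $[t_n/2,T]$, with a constant that depends on $\epsilon$ and $u$. Hence
\[
\mathcal Z:=\sup_n\,\sup_{t_n\le t\le T}2^n\,t^{(1+q-\eta)/q}\,\|Q^n\|^*_{n,t}
\]
is finite. Only the scales with $t_n\le T$ contribute to $\mathcal Z$ and to the right hand side of \eqref{EqWhitney}. Lemma \ref{LemShift} therefore gives
\begin{equation}\label{EqX}
\mathcal X\lesssim\mathcal Z+T^{\nu/(2q)}.
\end{equation}

\smallskip

$\bullet$ \textit{The a priori bound.} Since $v^{n+1}=v^n+K_n\sF^n(v^n)+K_nQ^n$, one has on $[t_n,T]$
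\begin{equation}\label{EqQ}
Q^n-Q^{n+1}=\mathcal E^n(v^n)+\mathcal A^nQ^n,
\end{equation}
where
\[
\mathcal A^nQ:=\int_0^1D\sF^{n+1}\Big((1-s)\big(v^n+K_n\sF^n(v^n)\big)+sv^{n+1}\Big)(K_nQ)\,ds .
\]
By \eqref{EqSchauder}, \eqref{EqPower} and causality, one has the stable estimate $\|\mathcal A^nQ\|^*_{n,t}\lesssim2^{-n\nu}\|Q\|^*_{n,t/2}$ for $t\ge t_n$. We bound $\|Q^n\|^*_{n,t/2}$ by means of $\mathcal Z$ if $t\ge2t_n$, and by \eqref{EqCrude} otherwise. With Proposition \ref{PropForce}(b), this gives for $t_n\le t\le T$
\[
\|Q^n\|^*_{n,t}\lesssim\sum_{i\ge n}\|Q^i-Q^{i+1}\|^*_{i,t}\lesssim(1+\mathcal Z)\,2^{-n(1+\nu)}\,t^{-(1+q-\eta)/q}.
\]
Therefore
\begin{equation}\label{EqZ}
\mathcal Z\lesssim T^{\nu/q}(1+\mathcal Z).
\end{equation}
The constants in \eqref{EqX} and \eqref{EqZ} depend only on $\Lambda$. For $T\le T_\Lambda$ small, the assumption $\mathcal X\le1$ thus implies $\mathcal Z\le1$ and $\mathcal X\le1/2$. By continuity in $T$, these bounds hold as long as $T\le T_\Lambda$ and the solution exists. So the solution exists up to $T_\Lambda$.

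\smallskip

$\bullet$ \textit{Differences.} Put $\mathfrak d:=\|\sM-\sM'\|+\|U_0-U'_0\|_{C^\eta}$. Define $\widetilde{\mathcal X}$ and $\widetilde{\mathcal Z}$ as above, from the differences of the two functions $G$ and of the two sequences $Q^n$. Both are finite. The difference of the two sections $U^n$ is $O(\mathfrak d+\widetilde{\mathcal X})$ in $[\cdot]_{n,\eta}$. Subtract the two identities \eqref{EqQ}, and use the stability of the estimates together with $\mathcal Z,\mathcal Z'\le1$. The arguments that gave \eqref{EqX} and \eqref{EqZ} now give
\[
\widetilde{\mathcal X}\lesssim\widetilde{\mathcal Z}+T^{\nu/(2q)}\big(\mathfrak d+\widetilde{\mathcal X}\big),\qquad\widetilde{\mathcal Z}\lesssim T^{\nu/q}\big(\mathfrak d+\widetilde{\mathcal X}+\widetilde{\mathcal Z}\big).
\]
After decreasing $T_\Lambda$ we get $\widetilde{\mathcal X}\lesssim\mathfrak d$, and the result follows from the formula for $U$.
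\end{proof}

\section{The renormalised equation on a manifold}\label{SecMain}

We now combine Theorem \ref{ThmBPHZ} and Proposition \ref{PropStability}. Write $\Psi^\epsilon$ for the field \eqref{EqPsi}. Recall that $\Psi^\epsilon=0$ and $\eta=\gamma$ when $\gamma>0$.

\begin{thm}\label{ThmMain}
Let $c^\epsilon$ be the natural counterterms of Theorem \ref{ThmBPHZ}; they depend neither on the geometry nor on $F_0,F_1$. Take any geometry, any subcritical system \eqref{EqMain}, and smooth sections $U_0^\epsilon$ that converge to $U_0$ in $C^\eta$. Let $u^\epsilon$ be the maximal smooth solution of \eqref{EqRen} with $u^\epsilon(0)=\Psi^\epsilon(0)+U_0^\epsilon$.

Then $\Psi^\epsilon$ converges in probability to a distribution $\Psi$. Moreover, there are a random time $T^*\in(0,\infty]$ and a random continuous section $U$ over $[0,T^*)\times M$ such that, for all $T,\delta>0$,
\[
\mathbb P\Big(T<T^*\ \text{ and }\ \sup_{t\le T}\big\|u^\epsilon(t)-\Psi^\epsilon(t)-U(t)\big\|_{C^\eta}>\delta\Big)\longrightarrow0\qquad(\epsilon\to0).
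\]
The supremum is taken to be infinite if $u^\epsilon$ explodes by time $T$. If $T^*$ is finite, then $\|U(t)\|_{C^\eta}\to\infty$ as $t\uparrow T^*$. The solution $u:=\Psi+U$ depends neither on the mollifier nor on the approximation of $U_0$.
\end{thm}

\begin{proof}
By Theorem \ref{ThmBPHZ}, every sequence $\epsilon\to0$ has a subsequence along which $\sM^\epsilon$ converges almost surely on every compact time interval. Fix such a subsequence and such a realisation. The sections $\bar f^\epsilon$ converge as distributions, by \eqref{EqPower} with $n=0$, and so do the $\Psi^\epsilon$.

Let $T^*$ be the supremum of the times $T$ such that $u^\epsilon-\Psi^\epsilon$ is eventually defined on $[0,T]$ and converges in $L^\infty([0,T],C^\eta)$. Call the limit $U$. Proposition \ref{PropStability} gives $T^*>0$. Suppose that $T^*$ is finite and that $\|U(t)\|_{C^\eta}$ is bounded along a sequence of times that increases to $T^*$. Proposition \ref{PropStability} then applies from each of these times with one value of $\Lambda$. It extends the convergence beyond $T^*$, which is a contradiction.

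The limit of $\sM^\epsilon$ is almost surely the same for all subsequences and all mollifiers. By Proposition \ref{PropStability}, two choices of approximations give the same $U$ up to the smaller of their times $T^*$. These times are then equal, by the explosion criterion. So $(\Psi,U,T^*)$ does not depend on the choices made, and the convergence holds in probability.
\end{proof}

Every object in the construction is intrinsic. An isomorphism of geometries that carries one system and its initial condition to another therefore carries the law of one solution to the law of the other.

\begin{cor}\label{CorFlat}
A term of \eqref{EqRen} that depends on $u$ has curvature weight $w<q$. In particular, for $q=2$ the counterterm is
\[
\sum_\tau\frac1{S(\tau)}\sum_{k\le-|\tau|}c^\epsilon_{\tau,k,0}\nabla^{(k)}F_\tau(u)+s^\epsilon(x),
\]
where the $c^\epsilon_{\tau,k,0}$ are the constants of flat space and $s^\epsilon$ is a deterministic source term. One has $s^\epsilon=0$ if $\alpha\ge-2$.
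\end{cor}

\begin{proof}
If $F_\tau(u)$ depends on $u$, then some derivative $D_p$ of the factor at some node is nonzero. Grafting $\CI_p(\zeta)$ on that node gives an admissible tree. By \eqref{EqLower}, $|\tau|+q-p+\alpha>\alpha$, so $w\le-|\tau|<q$. For $q=2$ this forces $w=0$, as there is no natural tensor of weight one. If $\alpha\ge-2$, then \eqref{EqLower} gives $w<2$ for every tree.
\end{proof}

We end with four examples. The first three have $q=2$.

\smallskip

$\bullet$ \textit{Generalised KPZ systems.} The system $(\partial_t-\Delta)u=f(x,u)(\nabla u,\nabla u)+F_1(x,u)\xi$ is subcritical for every $\alpha>-2$, with $\gamma>0$ as small as one likes. It is renormalised on every closed manifold by the flat constants. This includes the parabolic Anderson model with spatial white noise on three-manifolds, and space-time noises with any $\beta\in(0,2)$ on surfaces.

\smallskip

$\bullet$ \textit{The $\Phi^4_{4-\delta}$ equation.} Take $d=4$, a space-time noise with $\beta>0$, trivial line bundles, $F_0=-u^3$ and $F_1=1$. Give $u$ and $\nabla$ the dimension $1$, and curvatures the dimension $2$. If $\tau$ has $m$ noises, then \eqref{EqDegree} with $\gamma'=-1$ shows that $F_\tau(u)$ has dimension $|\tau|+3-m(\alpha+3)$. Since $\alpha>-3$, every counterterm has dimension at most $2$. It is also a scalar, and it is odd in $u$ because $m$ is even. The counterterm is thus $C_\epsilon u$, with the same constant on all closed four-manifolds.

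\smallskip

$\bullet$ \textit{The Yang--Mills--DeTurck flow.} Take $d=3$, a principal bundle $P$ with compact structure group and an invariant scalar product on its Lie algebra, and a smooth connection $A_0$. Write $A=A_0+u$, with $u$ a section of $E=E'=T^*M\otimes\mathrm{ad}P$, and consider
\[
\partial_tu=-d_A^*F_A-d_Ad_{A_0}^*u+W,
\]
where $F_A$ is the curvature of $A$ and $W$ is a space-time white noise. On the flat torus this equation was solved by Chandra, Chevyrev, Hairer and Shen \cite{CCHS}. By the Weitzenb\"ock formula it has the form \eqref{EqMain}, with $\alpha=-5/2$ and with $F_0$ an equivariant polynomial of dimension $3$ in $u$, the curvatures and their derivatives. As above, the counterterms have dimension at most $2$. The element $-\mathrm{Id}$ of $O(3)$ acts by $(-1)^k$ on terms of dimension $k$, and by $-1$ on $E$. So only dimension $1$ survives. The counterterm is $C_\epsilon u$, where $C_\epsilon$ is an invariant endomorphism of the Lie algebra that depends on none of $M$, $g$, $P$ and $A_0$. We do not address the choice of the finite part of $C_\epsilon$ that should make the limit a process on gauge orbits.

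\smallskip

$\bullet$ \textit{A curvature-dependent mass.} Take $q=4$, $d=6$ and $(\partial_t+\Delta^2)u=-u^3+W$, with a space-time white noise. The trees that contribute are $\CI_0(\zeta)^2$, of degree $-2$, and trees of degree $0$ with four noises. The counterterm is $(C_\epsilon+C'_\epsilon\,\mathrm{Scal})\,u$, with two constants common to all closed six-manifolds.

\end{document}
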